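\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\B}{\mathfrak B}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cU}{\mathcal U}
\newcommand{\zem}{\mathfrak Z}
\newcommand{\T}{\mathsf T}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\Rep}{\mathsf{Rep}\,}
\newcommand{\Vect}{\mathsf{Vect}}
\newcommand{\YD}[1]{{}^{#1}_{#1}\mathcal{YD}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\Res}{Res}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
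\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Realization of small quantum groups by parafermionic screenings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every simple Lie algebra we construct a two-parameter family of simple $C_2$-cofinite vertex operator algebras, and we prove that their representation categories are braided equivalent to those of small quasi-quantum groups. The root of unity is $q=e^{-\pi\ii m/p}$, where $m$ times the lacing number divides $p-1$, and the Cartan part is an arbitrary compatible metric group. The algebras are kernels of screening operators given by sums of exponentials.

As applications, we realize Lusztig's small quantum groups at roots of unity of odd order in all Dynkin types, and the braided reverses and Drinfeld centers of the simply-laced Feigin--Tipunin categories. The boundary case $m=p-1$ of the family is the logarithmic Kazhdan--Lusztig conjecture in types ADE.
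\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The modules of a simple, self-contragredient, $\N$-graded, $C_2$-cofinite vertex operator algebra (VOA) form a modular tensor category, in general not semisimple \cite{Mc26}. On the algebraic side, the main source of such categories are the small quantum groups. These are Lusztig's Hopf algebras at roots of unity of odd order \cite{Lu}, and their quasi-Hopf versions constructed by Gainutdinov, Lentner and Ohrmann \cite{GLO}. One would like to know which small quantum groups come from VOAs.

The logarithmic Kazhdan--Lusztig conjecture \cite{FGST,FT,AM14,GLO} proposes an answer for $q=e^{\pi\ii/p}$, with $p$ divisible by the lacing number $r$ of $\g$. The candidate is the Feigin--Tipunin algebra, the joint kernel of the operators $\oint e^{-\alpha_i/\sqrt p}$ on a lattice VOA. For $\mathfrak{sl}_2$ the conjecture is a theorem \cite{GN,CLR}. In higher rank, Sugimoto proved simplicity in types ADE when $p$ is large enough \cite{Su}. Lentner derived the equivalence from two hypotheses, namely $C_2$-cofiniteness and a formula for Frobenius--Perron dimensions \cite{Le25}.

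Even the full conjecture reaches only a small part of the quantum groups. It says nothing about the complex conjugate root of unity, which is needed for Drinfeld centers. In non-simply-laced types it also misses Lusztig's original algebras, where long and short root vectors have the same nilpotency order.

The idea of this article is to replace each exponential by a sum of exponentials. Equivalently, we screen with a level $k$ parafermion times an exponential, as in the free field description of diagonal cosets \cite{KMQ,BNY}. Our main result, Theorem~\ref{thm:main}, is the following.

\medskip
\noindent\emph{Let $\g$ be any simple Lie algebra, let $k,m\ge1$, and put $p=rkm+1$ and $q=e^{-\pi\ii m/p}$. For every choice of Cartan part there is a simple $C_2$-cofinite VOA $\W$ such that $\Rep\W$ is braided equivalent to the representation category of the small quasi-quantum group of $\g$ at $q$.}
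\medskip

The weights of $\W$ are integers when $m$ is even, and they lie in $\frac12\N$ in general. For $k=r=1$ we recover the simply-laced Feigin--Tipunin algebras. For $\g=\mathfrak{sl}_2$ and $k=2$ our screening is that of the $N=1$ triplet algebra \cite{AM09}. For $m=1$ and $r=1$ we obtain the reverse of the Feigin--Tipunin category. In type A a realization of this reverse, by a different construction, was conjectured in \cite{CDGG}. We do not reach all roots of unity, see Remark~\ref{rem:open}.

We now describe the steps.

In Section~\ref{sec:prelim} we fix the categories, and write the integral of the Nichols algebra as a product of divided powers.

In Section~\ref{sec:W} we define $\W$ inside a lattice VOA $\V$. Iterated integrals of the screening fields converge and obey the quantum shuffle product, as in \cite{ST,Le21}. The key point is that the integral of the Nichols algebra gives a \emph{surjective} $\W$-module map $\T:\V'\to\W$. We prove this by factoring $\T$ into rank one integrals with positive integrands. Simplicity and self-duality follow.

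In Section~\ref{sec:C2} we prove that $\V'$ is $C_2$-cofinite relative to $\W$. Relative quotients of this kind are used for finite orbifolds in \cite{Ri}. Our argument is different: it bounds the charges first, and then uses a holonomic system, in the spirit of \cite{FF,ES}.

In Section~\ref{sec:cat} we identify $\Rep\W$. We follow the strategy of \cite{CLR,Le25}, which reconstructs the category from the commutative algebra $\V$. A Morita duality argument replaces the hypothesis on Frobenius--Perron dimensions.

Section~\ref{sec:app} contains the applications. Two technical statements are proved in the appendices.

\section{Preliminaries}\label{sec:prelim}

\subsection{Small quasi-quantum groups}

Let $\g$ have simple roots $\alpha_i$, $i\in I$, root lattice $\Lambda_R$, weight lattice $\Lambda_W$ and Weyl vector $\rho$. Short roots have square length $2$. We put $d_i=(\alpha_i,\alpha_i)/2$ and $r=\max d_i$. Throughout,
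\[
k,m\ge1,\qquad p=rkm+1,\qquad q=e^{-\pi\ii m/p}.
\]

\begin{definition}
A \emph{Cartan datum} consists of a finite abelian group $G$, a non-degenerate quadratic form $Q:G\to\C^\times$, and a homomorphism $\phi:\Lambda_R\to G$ with $Q(\phi\gamma)=q^{(\gamma,\gamma)}$. Let $\cC=\Vect_G^Q$ be the corresponding pointed braided category and let $X_i\in\cC$ be simple of degree $\phi(\alpha_i)$. We put
\[
\cU_q(\g,G):=\YD{\B(X)}(\cC),\qquad X=\textstyle\bigoplus_iX_i,
\]
the category of Yetter--Drinfeld modules over the Nichols algebra of $X$.
\end{definition}

This is the categorical form of the construction in \cite[Sec.~5]{GLO}: one takes the Drinfeld double of the biproduct and identifies its two Cartan parts. As in \cite{CLR,Le25}, we use it as the definition of the representation category of the small quasi-quantum group.

\subsection{The quantum shuffle algebra}

Let $\mathrm{Sh}$ be the $\Lambda_R$-graded space with basis the words $[i_1\dots i_n]$ in $I$. The product $a*b$ of two words is the sum of their shuffles, with a factor $q^{(\alpha_i,\alpha_{i'})}$ whenever a letter $i'$ of $b$ precedes a letter $i$ of $a$. With deconcatenation, $\mathrm{Sh}$ is a connected graded braided Hopf algebra. The letters $x_i=[i]$ generate the Nichols algebra $\B$ of the braiding $q^{(\alpha_i,\alpha_{i'})}$ \cite{Ro}.

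Every $q^{2d_i}$ has order $p>r$, so the braiding is of Cartan type $\g$. Hence $\B$ has a PBW basis with one generator of height $p$ for each positive root \cite{He}. As a finite-dimensional connected Hopf algebra it has a one-dimensional socle, which lies in the top degree $2(p-1)\rho$.

Fix a reduced word $w_\circ=s_{i_\ell}\cdots s_{i_1}$ for the longest element of the Weyl group. Put $w_t=s_{i_t}\cdots s_{i_1}$ and $n_t=(p-1)\langle w_{t-1}\rho,\alpha_{i_t}^\vee\rangle$, with $w_0=1$, and
\[
\Theta:=[i_\ell^{\,n_\ell}]*\dots*[i_1^{\,n_1}].
\]

\begin{lemma}\label{lem:Theta}
$\Theta$ has degree $2(p-1)\rho$, lies in $\B$, and satisfies $x_i*\Theta=\Theta*x_i=0$ for all $i$.
\end{lemma}

\begin{proof}
The degree is $(p-1)(\rho-w_\circ\rho)$. For an indeterminate $q$, the word $[i^n]$ is a power of $q$ times the divided power $x_i^{(n)}$. By the quantum Verma identities \cite[39.3.7]{Lu}, $\Theta$ is therefore independent of the reduced word up to a power of $q$. This is an identity over $\Z[q^{\pm1}]$, so it specializes. We have $n_1=n_\ell=p-1$, and any $i$ can be the first or the last letter of a reduced word. Since $x_i*[i^{p-1}]=[i^{p-1}]*x_i=0$, the last claim follows.

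Finally, $\mathrm{Sh}$ is a free graded left module over its Hopf subalgebra $\B$. So the elements killed by all $x_i$ form $\mathrm{soc}(\B)*\mathrm{Sh}$, and in degree $2(p-1)\rho$ this space is $\mathrm{soc}(\B)$.
\end{proof}

\subsection{Commutative algebras and reconstruction}\label{sec:facts}

We use the following results. Here $\Rep$ denotes grading-restricted generalized modules.
\begin{enumerate}[(F1)]
\item If $\W$ is a simple, self-contragredient, $\N$-graded, $C_2$-cofinite VOA, then $\cD=\Rep\W$ is a modular tensor category \cite{Mc26}. It is the module category of a finite-dimensional subquotient of the mode algebra of $\W$ \cite{MNT}.
\item A conformal extension $\V\supset\W$ is a commutative algebra $A\in\cD$, and $\Rep\V$ is the braided category $\cD_A^{\rm loc}$ of local modules \cite{CKM}.
\item If $A$ is simple, it is exact \cite{CSZ}. Then $\cD_A$ is a finite tensor category, and the free module functor $F:\cD\to\cD_A$ identifies $\cD$ with the Drinfeld center of $\cD_A$ relative to $\cD_A^{\rm loc}$ \cite{SY,CLR}.
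\item Let $\cC$ be a central tensor subcategory of a finite tensor category $\cA$. Let $\Omega:\cA\to\cC$ be an exact tensor functor which is the identity on $\cC$ and sends the half-braidings to those of $\cC$. Then $\cA$ is the category of modules over a Hopf algebra $\mathfrak N\in\cC$, with forgetful functor $\Omega$ \cite{LM}. Its relative center is $\YD{\mathfrak N}(\cC)$ \cite{CLR}.
\item A finite-dimensional connected graded Hopf algebra in Yetter--Drinfeld modules over a finite abelian group is a Nichols algebra if it is generated in degree one \cite{An}.
\end{enumerate}

\section{Definition of a vertex algebra $\W$}\label{sec:W}

We start from the following data.
\begin{itemize}
\item Let $\tilde\g$ be the simply-laced algebra that folds to $\g$. Thus $\tilde\g=\g$ if $r=1$, and $\tilde\g=D_{n+1},A_{2n-1},E_6,D_4$ for $\g=B_n,C_n,F_4,G_2$.
\item Let $J$ be the set of nodes of $\tilde\g^{\oplus k}$ and $\tilde C$ its Cartan matrix. Folding and identifying the $k$ copies gives $J=\bigsqcup_{i\in I}J_i$. Each $J_i$ consists of $rk/d_i$ pairwise non-adjacent nodes.
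\item Let $M=\bigoplus_{j\in J}\Z a_j$, and let $x\mapsto\bar x$ be the map $M\to\Lambda_R$ with $\bar a_j=\alpha_i$ for $j\in J_i$. We view $\tilde C$ as a bilinear form on $M$ and define
\begin{equation}\label{eq:form}
(x,y):=\tilde C(x,y)-\tfrac mp(\bar x,\bar y).
\end{equation}
\end{itemize}
On each copy of $\tilde\g$, the map $x\mapsto\bar x$ is $\sqrt r$ times an orthogonal projection. Hence $(\bar x,\bar x)\le rk\,\tilde C(x,x)$, and $(x,x)\ge\tilde C(x,x)/p$. So \eqref{eq:form} is positive definite.

For $\gamma=\sum c_i\alpha_i$ put $\hat\gamma=\sum_ic_i|J_i|^{-1}\sum_{j\in J_i}a_j$. For $j\in J_i$ we have $\sum_{j'\in J_{i'}}\tilde C_{jj'}=(\alpha_i,\alpha_{i'})/d_{i'}$. This gives
\begin{equation}\label{eq:hat}
(\hat\gamma,x)=\frac{(\gamma,\bar x)}{rkp}\qquad(x\in M\otimes\R).
\end{equation}
We set
\[
\lambda_0:=-2(p-1)\rho,\qquad \mu:=\hat\lambda_0\in mM,\qquad h(\nu):=\tfrac12(\nu,\nu-\mu).
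\]
Then $(\mu,a_j)=-2md_i/p$ for $j\in J_i$, and $h(a_j)=1$.

An even lattice $L$ of full rank in a Euclidean space $\h\supset M$ is called \emph{admissible} if $M\subset L^*$ and $a_j-a_{j'}\in L$ whenever $j,j'\in J_i$. It defines a Cartan datum by
\[
G=L^*/L,\qquad Q(\nu)=e^{\pi\ii(\nu,\nu)},\qquad \phi(\alpha_i)=a_j+L\quad(j\in J_i).
\]
Every Cartan datum arises in this way, by Appendix~\ref{app:lattice}.

Let $\V=\V_L$ be the lattice VOA, with the standard conformal vector shifted by $\frac12\mu_{-2}\one$. Then $e^\nu$ has weight $h(\nu)$. The weights of $\V$ are integers if $\mu\in2L^*$, for instance if $m$ is even. Otherwise they lie in $\frac12\Z$, and $\V$ is still purely even. Define
\[
S_i:=\sum_{j\in J_i}e^{a_j},\qquad \zem_i:=\Res_zS_i(z):\V\to X_i,\qquad \W:=\bigcap_{i\in I}\ker\zem_i,
\]
where $X_i=\V_{a_j+L}$. The $S_i$ are primary of weight one, so $\W$ is a conformal subalgebra of $\V$. Its central charge is $\dim\h-12m(p-1)(\rho,\rho)/p$.

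\begin{theorem}\label{thm:main}
Let $L$ be an admissible lattice.
\begin{enumerate}
\item $\W$ is simple and self-contragredient, it has no negative weights, and $\W_0=\C\one$.
\item $\W$ is $C_2$-cofinite.
\item There is an equivalence of braided tensor categories $\Rep\W\simeq\cU_q(\g,G)$.
\end{enumerate}
\end{theorem}

\begin{example}\label{ex:FT}
For $k=r=1$ the form \eqref{eq:form} is $\tilde C/p$. We can take $a_i=-\alpha_i/\sqrt p$ and $L=\sqrt p\Lambda_R$. Then $\W$ is the Feigin--Tipunin algebra.

For $\g=\mathfrak{sl}_2$ and $k=2$ we have $a_{1,2}=\alpha\pm\beta$ with $\alpha\perp\beta$, $(\beta,\beta)=1$ and $(\alpha,\alpha)=1/p$. So $S$ is a free fermion times $e^\alpha$.
\end{example}

We prove part (1) in this section, and parts (2) and (3) in the next two.

\subsection{Vertex operators}

Let $F_\nu$ be the Fock space of charge $\nu$. For $\gamma\in\Lambda_R$ let $\V_{(\gamma)}=\bigoplus_{\nu\in\phi(\gamma)}F_\nu$, and put $\mathbb V=\bigoplus_\gamma\V_{(\gamma)}$. The pairs $(\nu,\gamma)$ with $\nu\in\phi(\gamma)$ form a free abelian group. On this group $q^{(\gamma,\gamma')}e^{-\pi\ii(\nu,\nu')}$ is an alternating bicharacter. We choose the shift operators $e_\nu$ on $\mathbb V$ with this commutator. As in \cite{DL}, put
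\[
Y(e^\nu,z)=E^-_\nu(z)E^+_\nu(z)\,e_\nu z^{\nu_0},\qquad E^\pm_\nu(z)=\exp\Big(-\sum_{\pm n>0}\frac{\nu_n}{n}z^{-n}\Big).
\]
This makes $\V_{(\gamma)}$ the simple $\V$-module of degree $\phi(\gamma)$, and it gives intertwining operators between these modules. We have $\Rep\V\simeq\cC$. The contragredient of $\V_{(\gamma)}$ is $\V_{(\lambda_0-\gamma)}$, with $F_\nu$ dual to $F_{\mu-\nu}$ \cite{DL,ALSW}. In particular $\V'=\V_{(\lambda_0)}$.

\begin{lemma}\label{lem:pole}
Let $0\ne y\in F_\beta\subset\V$ and $0\ne v\in F_\nu$. Then $Y(y,z)v\neq0$, and the lowest power of $z$ that occurs in it is at most $(\beta,\nu)$.
\end{lemma}

\begin{proof}
Up to a constant, $Y(y,z)v=z^{(\beta,\nu)}E^-_\beta(z)f(z)$. Here $f(z)$ is a normally ordered polynomial in the Heisenberg fields, applied to $E^+_\beta(z)v$. Regard $y$, $v$ and the coefficients of $f$ as polynomials in the creation operators. In degree $\deg y+\deg v$, the coefficient of $z^0$ in $f(z)$ is the product of the top parts of $y$ and $v$. It is therefore non-zero. Since $E^-_\beta(z)=1+O(z)$, the claim follows.
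\end{proof}

We call $\gamma\in L$ \emph{dominant} if $(\gamma,a_j)\ge0$ for all $j$. Then $e^\gamma\in\W$. The $a_j$ are linearly independent, so every element of $L$ is a difference of dominant ones.

\subsection{Screening integrals}

For $x\in F_\nu$ and $x'$ in the graded dual of $\mathbb V$,
\begin{equation}\label{eq:corr}
\langle x',S_{i_1}(z_1)\cdots S_{i_n}(z_n)x\rangle=\sum_{j_u\in J_{i_u}}P_{\mathbf j}(z)\prod_uz_u^{(a_{j_u},\nu)}\prod_{u<v}(z_u-z_v)^{\kappa_{uv}},
\end{equation}
where $\kappa_{uv}=(a_{j_u},a_{j_v})$ and the $P_{\mathbf j}$ are Laurent polynomials. We take $\arg z_u\in(0,2\pi)$ and $(z_u-z_v)^s=z_u^s(1-z_v/z_u)^s$, with the principal branch. For $z_u=e^{\ii\theta_u}$ this means
\begin{equation}\label{eq:branch}
(z_u-z_v)^s=|z_u-z_v|^s\,e^{\ii s(\theta_u+\theta_v\mp\pi)/2}\qquad\text{for }\theta_u\lessgtr\theta_v.
\end{equation}
Hence $S_i(z_u)S_{i'}(z_v)=q^{(\alpha_i,\alpha_{i'})}S_{i'}(z_v)S_i(z_u)$ for $\theta_u>\theta_v$. The next lemma is proved in Appendix~\ref{app:estimate}.

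\begin{lemma}\label{lem:dom}
Let $z_u=R_u(\theta_u)e^{\ii\theta_u}$, where the functions $R_u$ take values in a fixed compact subset of $(0,\infty)$. Then $\prod_{u<v}|z_u-z_v|^{\kappa_{uv}}$ is bounded by an integrable function on $(0,2\pi)^n$ that does not depend on the $R_u$.
\end{lemma}

We can therefore define, through its matrix coefficients,
\[
\cI([i_1\dots i_n]):=\int_{0<\theta_1<\dots<\theta_n<2\pi}S_{i_1}(z_1)\cdots S_{i_n}(z_n)\,dz_1\cdots dz_n,\qquad z_u=e^{\ii\theta_u}.
\]
We extend $\cI$ linearly to $\mathrm{Sh}$. In general $\cI(b)$ maps $\mathbb V$ to its algebraic completion. By the exchange relation, $\cI(a*b)$ is the integral over the product of the two simplices, with the fields of $a$ to the left of those of $b$.

\begin{proposition}\label{prop:int}
Let $a,b\in\mathrm{Sh}$ be homogeneous and let $\lambda\in\Lambda_R$.
\begin{enumerate}
\item If $\cI(b)x\in\mathbb V$, then $\cI(a*b)x=\cI(a)\cI(b)x$.
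\item If $(\alpha_i,\lambda)+d_i(N-1)\in p\Z$, then $\cI([i^N])$ preserves conformal weights on $\V_{(\lambda)}$.
\item If $b\in\B$ and $\cI(b)$ preserves conformal weights on $\V_{(\lambda)}$, then it is a $\W$-module map there.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Put the variables of $a$ on a circle of radius $R>1$. The expansion in intermediate states is the binomial expansion of the mixed factors in \eqref{eq:corr}, and it converges uniformly. So the integral is that of the fields of $a$, applied to the vector $\cI(b)x$. Now let $R\to1$ and use Lemma~\ref{lem:dom}.

(2) For $j,j'\in J_i$ we have $(a_j,a_{j'})=2\delta_{jj'}-2md_i/p$, and the operators $e_{a_j}$ commute. By \eqref{eq:branch}, each term of \eqref{eq:corr} on the simplex equals
\begin{equation}\label{eq:rankone}
e^{-\frac{\pi\ii}2\sum_{u<v}\kappa_{uv}}\,P_{\mathbf j}(z)\prod_{u<v}|z_u-z_v|^{\kappa_{uv}}\prod_uz_u^{\epsilon_u},\qquad \epsilon_u=(a_{j_u},\nu)+\tfrac12\sum_{v\ne u}\kappa_{uv}.
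\end{equation}
We have $\epsilon_u\equiv-\frac mp\big((\alpha_i,\lambda)+d_i(N-1)\big)\equiv0$ modulo $\Z$. So the sum of these terms over $\mathbf j$ is a single-valued symmetric function on the torus. Its integral over the simplex is $1/N!$ times its integral over the torus, a cycle of the type used in \cite{TK}. By rotation invariance this integral vanishes unless $x$ and $x'$ have the same weight.

(3) Let $y\in\W$. Inserting $Y(y,\zeta)$ in \eqref{eq:corr} replaces $P_{\mathbf j}$ by a rational function with poles only at $z_u=0$, $\zeta=0$ and $z_u=\zeta$. The result does not depend on the position of the insertion. Its residue at $z_u=\zeta$ vanishes, because $\zem_{i_u}y=0$.

The element $b$ is a combination of monomials $x_{i_1}*\dots*x_{i_n}$. For such a monomial, $\cI$ is the integral over all of $(0,2\pi)^n$. Fix $\zeta\notin[0,\infty)$. Integrate instead over Lipschitz loops $z_u=R_u(\theta)e^{\ii\theta}$ that avoid $\zeta$, with $R_u(0)=R_u(2\pi)=1$ and $R_1>\dots>R_n$ on $(0,2\pi)$. Any two such families are connected by moving one loop at a time. By Fubini's theorem, Cauchy's theorem and the vanishing of the residues, the integral does not depend on the family. For $b$ we thus obtain a holomorphic function $f(\zeta)$ on $\C\setminus[0,\infty)$.

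If $|\zeta|\ne1$, we can move all loops onto the unit circle by Lemma~\ref{lem:dom}. This gives
\[
f(\zeta)=\langle x',Y(y,\zeta)\cI(b)x\rangle\quad(|\zeta|>1),\qquad f(\zeta)=\langle x',\cI(b)Y(y,\zeta)x\rangle\quad(|\zeta|<1).
\]
Both expressions are Laurent polynomials, since $\cI(b)$ preserves weights. So they are equal.
\end{proof}

\subsection{A trace}

\begin{proposition}\label{prop:trace}
A non-zero multiple $\T$ of $\cI(\Theta)$ is a surjective $\W$-module map $\V'=\V_{(\lambda_0)}\to\W$ with $\T e^\mu=\one$. It vanishes on the images of the maps $\Res_zS_i(z):\V_{(\lambda_0-\alpha_i)}\to\V_{(\lambda_0)}$.
\end{proposition}

\begin{proof}
For $0\le t\le\ell$ put $\lambda_t=-(p-1)(\rho+w_t\rho)$ and $\nu_t=\hat\lambda_t$. Then $\nu_0=\mu$ and $\nu_\ell=0$. By \eqref{eq:hat}, $h(\nu_t)$ is a multiple of $(w_t\rho,w_t\rho)-(\rho,\rho)$, so $h(\nu_t)=0$.

Fix $t\ge1$ and write $i=i_t$ and $N=n_t=(p-1)b$, where $b=\langle w_{t-1}\rho,\alpha_i^\vee\rangle$. Then
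\[
\nu_t-\nu_{t-1}=md_ib\sum_{j\in J_i}a_j,\qquad(\alpha_i,\lambda_{t-1})+d_i(N-1)=-d_ip .
\]
By Proposition~\ref{prop:int}(2), $\cI([i^N]):\V_{(\lambda_{t-1})}\to\V_{(\lambda_t)}$ preserves weights. We claim that it maps $e^{\nu_{t-1}}$ to a non-zero multiple of $e^{\nu_t}$.

The charges that can occur in the image are $\nu_t+\xi$ with $\xi\in M$ and $\bar\xi=0$. By \eqref{eq:hat}, such a $\xi$ is orthogonal to $\nu_t$ and $\mu$. Hence $h(\nu_t+\xi)=\frac12(\xi,\xi)$. The image has weight zero, so it is a multiple of $e^{\nu_t}$.

The coefficient is the integral of the terms \eqref{eq:rankone} in which every $j\in J_i$ occurs $md_ib$ times. In all these terms the phase is the same, and $P_{\mathbf j}$ is the same non-zero constant. Moreover $(\alpha_i,w_{t-1}\rho+w_t\rho)=0$, so \eqref{eq:hat} gives
\[
\epsilon_u=\tfrac12(a_{j_u},\nu_{t-1}+\nu_t)-\tfrac12(a_{j_u},a_{j_u})=-\tfrac{md_i}p-\big(1-\tfrac{md_i}p\big)=-1 .
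\]
Since $dz_u/z_u=\ii\,d\theta_u$, we are integrating a non-zero constant times a positive function. This proves the claim.

By Proposition~\ref{prop:int}(1), $\cI(\Theta)$ is the composite of these $\ell$ maps. So it preserves weights, and we can normalize it by $\T e^\mu=\one$. By Lemma~\ref{lem:Theta} and Proposition~\ref{prop:int}(3), it is $\W$-linear.

On $\V$ and on $\V_{(\lambda_0-\alpha_i)}$ the field $S_i(z)$ is single-valued; in the second case this is because $(a_j,\mu-a_j)=-2$. On these two modules, $\cI(x_i)=2\pi\ii\Res_zS_i(z)$. The relation $x_i*\Theta=0$ now shows that the image of $\T$ lies in $\W$, and $\Theta*x_i=0$ gives the last assertion. The image is a submodule containing $\one$, so it is $\W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
The spaces of intertwining operators between simple $\V$-modules have dimension at most one, and $S_i$ is primary of weight one. So the transpose of $\zem_i$ is a non-zero multiple of $\Res_zS_i(z):\V_{(\lambda_0-\alpha_i)}\to\V'$. Hence $\W'$ is the quotient of $\V'$ by the images of these maps, and $\T$ induces a surjection $\W'\to\W$. Both sides have the same graded dimension, so it is an isomorphism.

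The zero mode $\mu_0$ preserves $\W$, because $(\mu,a_j)$ is constant on each $J_i$. Let $\W[s]$ be its eigenspaces. By \eqref{eq:hat}, $\T$ lowers the eigenvalue of $\mu_0$ by $(\mu,\mu)$. It therefore identifies $\W[s]'$ with $\W[-s]$.

Now $L_0=L_0^{\rm std}-\frac12\mu_0$. So for $s\le0$ the weights of $\W[s]$ are positive, apart from the line $\C\one$. By duality they are also positive for $s>0$.

Finally, a non-zero ideal pairs non-trivially with $\W$ under the invariant form. By invariance it pairs non-trivially with $\one$. So it meets $\W_0=\C\one$, and $\W$ is simple.
\end{proof}

\section{$C_2$-cofiniteness}\label{sec:C2}

Let $C_2(\W,\V')$ be the span of the vectors $y_{(-2)}x$ with $y\in\W$ and $x\in\V'$. The map $\T$ sends it into $C_2(\W)$. So Theorem~\ref{thm:main}(2) follows from the next proposition.

\begin{proposition}\label{prop:C2}
The annihilator $K\subset\V$ of $C_2(\W,\V')$ is finite-dimensional.
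\end{proposition}

We first need elements of $\W$ with charges in all directions.

\begin{lemma}\label{lem:dense}
$\T F_\nu\ne0$ for every $\nu\in\mu+L$.
\end{lemma}

\begin{proof}
Write $\nu+\gamma=\mu+\gamma'$ with $\gamma,\gamma'$ dominant. We have $\T\,Y(e^{\gamma'},z)e^\mu=Y(e^{\gamma'},z)\one\ne0$, so $\T F_{\nu+\gamma}\ne0$. The coefficients of $Y(e^\gamma,z)F_\nu$ span $F_{\nu+\gamma}$, because $E^\pm_\gamma(z)$ are invertible. Since $\T$ commutes with $Y(e^\gamma,z)$, it cannot vanish on $F_\nu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:C2}]
Let $y\in\W$ have weight $\Delta_y$. The formula for the contragredient action shows that
\begin{equation}\label{eq:K}
Y(y,z)K\subset z^{-2\Delta_y}\V[[z]].
\end{equation}
Choose a total order on $L$ compatible with addition. The \emph{leading term} of a vector is its non-zero component of largest charge. Let $K_\nu\subset F_\nu$ be the span of the leading terms of charge $\nu$ of weight vectors in $K$. Then $\dim K=\sum_\nu\dim K_\nu$. Taking components of top charge, we see that \eqref{eq:K} still holds with $K$ replaced by $K_\nu$ and $y$ replaced by its leading term.

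\smallskip
\emph{Step 1: only finitely many $K_\nu$ are non-zero.} Let $K_\nu\ne0$ and let $y\in\W$ have leading charge $\beta$. Lemma~\ref{lem:pole} and \eqref{eq:K} give $(\beta,\nu)\ge-2\Delta_y$. The map $\T$ changes charges by a bounded amount. So by Lemma~\ref{lem:dense}, leading charges of elements of $\W$ occur within bounded distance of every point of $L$. We can choose finitely many of them that positively span $\h$. The corresponding inequalities confine $\nu$ to a bounded set.

\smallskip
\emph{Step 2: a description of $K_\nu$.} Choose a basis $\gamma_1,\dots,\gamma_s$ of $\h$ consisting of dominant vectors, with dual basis $\beta_1,\dots,\beta_s$. Identify $F_\nu$ with the $s$-th tensor power of the ring of symmetric functions, so that $-(\beta_l)_{-n}$ is the $n$-th power sum in the $l$-th factor. Then $E^+_{\gamma_l}(z)$ adjoins the variable $z^{-1}$ to the $l$-th alphabet. The series $E^-_{\beta_l}(t)$ is the generating function $\sum_n(-t)^ne_n$ of the elementary symmetric functions in that alphabet.

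Apply \eqref{eq:K} to $y=e^{\gamma_l}$. It gives $d\ge1$ such that all elements of $K_\nu$ have degree at most $d$ in each variable. Symmetric functions with this property are spanned by products of at most $d$ elementary ones. So $K_\nu$ lies in the span of the coefficients of
\[
\Psi(t)=\prod_{l=1}^s\prod_{b=1}^dE^-_{\beta_l}(t_{lb})\,e^\nu .
\]
These coefficients are linearly independent, apart from the symmetry under $\Sigma=(\mathfrak S_d)^s$. Hence each $v\in K_\nu$ equals $f(\Psi)$ for a unique finitely supported $\Sigma$-invariant functional $f$ on $\C[t]$.

\smallskip
\emph{Step 3: $K_\nu$ is finite-dimensional.} The non-negative Heisenberg modes act on $\Psi$ by multiplication with polynomials in $t$. For $n\ge1$ this gives
\[
L_n\Psi=D_n\Psi,\qquad D_n=\sum_{l,b}t_{lb}^{\,n+1}\frac{\partial}{\partial t_{lb}}+\varphi_n(t),
\]
where $\varphi_n$ is a $\Sigma$-invariant polynomial. By \eqref{eq:K} for the conformal vector, $L_nv=0$ for $n\ge3$. Thus $f$ vanishes on $\sum_{n\ge3}D_n\C[t]$.

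Let $\mathsf D$ be the Weyl algebra and consider the right module $\mathsf M=\mathsf D/\sum_{n\ge3}D_n\mathsf D$. Its characteristic variety lies in the set
\[
\Big\{(t,\xi):\ \sum_{l,b}t_{lb}^{\,n+1}\xi_{lb}=0\ \text{ for all }n\ge3\Big\}.
\]
The points $t$ whose coordinates take exactly $c$ distinct non-zero values form a set of dimension $c$. Over such a point the equations impose $c$ independent linear conditions on $\xi$. So $\mathsf M$ is holonomic. By Bernstein's finiteness theorem for de Rham cohomology \cite[Ch.~1]{Bj}, the space
\[
\mathsf M\otimes_{\mathsf D}\C[t]=\C[t]\Big/\sum_{n\ge3}D_n\C[t]
\]
is finite-dimensional. Hence so is $K_\nu$.
\end{proof}

\section{The representation category}\label{sec:cat}

We now prove Theorem~\ref{thm:main}(3). Until Section~\ref{sec:half} we assume that the weights are integers. By (F1)--(F3), the category $\cD=\Rep\W$ is modular and $A=\V$ is a simple commutative algebra in it. The right $A$-modules form a finite tensor category $\cA=\cD_A$, whose local objects form $\cC$.

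Each $\zem_i:A\to X_i$ is a \emph{derivation} in $\cD$. This means that $(\mathrm{id},\zem_i)$ is an algebra map from $A$ to the square-zero extension $A\oplus X_i$. By the definition of $\W$, the joint kernel of the $\zem_i$ is the unit object.

\subsection{Simple objects}

A right module $(P,\varrho)$ has two left actions, $\varrho\circ c_{A,P}$ and $\varrho\circ c_{P,A}^{-1}$. Each makes $P$ a bimodule, and they agree exactly when $P$ is local. We call a bimodule \emph{symmetric} if it is of the first kind.

\begin{proposition}\label{prop:pointed}
Every simple object of $\cA$ lies in $\cC$.
\end{proposition}

\begin{proof}
The bimodules form a finite tensor category $\cB$ Morita equivalent to $\cD$. Hence $\FP\cB=\FP\cD$ \cite[\S7.16]{EGNO}. The symmetric bimodules form a tensor subcategory, which is a copy of $\cA$. Let $\cB_0\subset\cB$ be the tensor subcategory of bimodules whose composition factors are symmetric.

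The category $\cA$ is an indecomposable right $\cB_0$-module category. It is also exact. Indeed, a projective $P\in\cB_0$ is a direct summand of $P\otimes_AP'$, where $P'$ is the projective cover of the unit in $\cA$. So the category $\cD_0$ of right exact $\cB_0$-module endofunctors of $\cA$ is a finite tensor category, with $\FP\cD_0=\FP\cB_0$. We claim that the tensor functor
\[
\Phi:\cD\to\cD_0,\qquad Y\mapsto Y\otimes(-),
\]
is fully faithful. By rigidity, it suffices to show that every morphism $\eta:\Phi(Y)\to\mathrm{id}$ comes from a morphism $Y\to\one$.

The component $\eta_A$ is left multiplication by a morphism $f:Y\to A$. For $E\in\cB_0$ we have $\eta_E=\eta_A\otimes_AE$, which is the left action of $f$ on $E$. In particular $f$ determines $\eta$. Moreover, the left action of $f$ on $E$ depends only on the underlying right module of $E$.

Apply this to two bimodule structures on the right module $A\oplus X_i$. The first is the symmetric one. In the second, $A$ acts on the left through $(\mathrm{id},\zem_i)$. Both lie in $\cB_0$, so $\zem_if=0$. This holds for all $i$, so $f$ factors through $\one$, which proves the claim.

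By \cite[\S6.3]{EGNO} we get $\FP\cD\le\FP\cB_0$, and therefore $\cB_0=\cB$. Now take a simple $P\in\cA$ with its second left action. It is a simple bimodule, hence symmetric. So $P$ is local.
\end{proof}

\subsection{A splitting}

Let $\mathfrak t\subset\h$ be the real span of the $\hat\alpha_i$. It contains $\mu$. By \eqref{eq:hat}, each $S_i$ is homogeneous for the zero modes of $\mathfrak t$, and their degrees are linearly independent. So $\W$ and $\V$ are graded by $\mathfrak t^*$.

\begin{lemma}\label{lem:der}
Let $Y\in\cC$ be simple and let $D:A\to Y$ be a non-zero derivation which shifts the $\mathfrak t$-eigenvalues by $s\in\mathfrak t^*$. Then $s(\mu)<0$.
\end{lemma}

\begin{proof}
The map $D$ is $\W$-linear and kills $\W$. Its kernel is a vertex subalgebra. Let $\gamma$ be dominant.

Suppose that $D$ kills $\h_{-1}\one$. Then it kills $F_0$, so $Y(e^\gamma,z)De^{-\gamma}=0$. Lemma~\ref{lem:pole} gives $De^{-\gamma}=0$. But the vectors $e^{\pm\gamma}$ generate $\V$, a contradiction.

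So there is $x\in\h_{-1}\one$ such that $Dx$ has a non-zero component, say of charge $\nu$. The polar part of $Y(e^\gamma,z)x$ is a multiple of $e^\gamma/z$. Hence $Y(e^\gamma,z)Dx$ is regular. By Lemma~\ref{lem:pole}, $(\gamma,\nu)\ge0$ for all dominant $\gamma$, so $\nu\in\sum_j\R_{\ge0}a_j$.

If $\nu=0$, the component is a Heisenberg vector orthogonal to all dominant $\gamma$, so it vanishes. Thus $\nu\ne0$, and $s(\mu)=(\nu,\mu)<0$.
\end{proof}

Consider $\W$-modules with a compatible $\mathfrak t^*$-grading. A character of $\mathfrak t^*$ acts on the tensor product of two of them by the universal property. This tensor product is spanned by coefficients of the universal intertwining operator on homogeneous vectors, and these are eigenvectors. So it is again graded, compatibly with associativity and braiding. The algebra in (F1) inherits the grading, so $\cD$ has a graded projective generator.

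Let $\tilde\cA$ be the tensor category of graded objects of $\cA$. Socles are stable under all characters, hence graded. So by Proposition~\ref{prop:pointed} the simple objects of $\tilde\cA$ are the $Y[s]$. Here $Y\in\cC$ is simple, and it is graded by its $\mathfrak t$-eigenvalues plus $s$. We call $s(\mu)$ the \emph{height} of $Y[s]$. Heights add under tensor products.

\begin{proposition}\label{prop:split}
There is a functor $\Omega:\cA\to\cC$ as in (F4), and the Hopf algebra $\mathfrak N$ is $\mathfrak t^*$-graded.
\end{proposition}

\begin{proof}
Let $0\to Y[s]\to P\to A\to0$ be a non-split extension in $\tilde\cA$. It does not split in $\cA$ either, so $P$ is not local. The difference of the two left actions on $P$ is right $A$-linear. It vanishes on $A\otimes Y$ and takes values in $Y$. It therefore comes from a non-zero morphism $D:A\to Y[s]$ of degree zero. Associativity of the two actions says that $D$ is a derivation. It shifts eigenvalues by $-s$, so $s(\mu)>0$ by Lemma~\ref{lem:der}.

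All simple objects are invertible. It follows that in every non-split extension of simple objects, the subobject has strictly larger height than the quotient. Hence each object of $\tilde\cA$ has a unique decreasing filtration by height. This filtration is exact in the object and compatible with tensor products, and its graded pieces are semisimple. Taking the associated graded and forgetting the grading gives an exact tensor functor $\Omega:\tilde\cA\to\cC$. It is unchanged by shifts, and by naturality it respects the half-braidings.

Any morphism of $\cA$ between graded objects is a finite sum of homogeneous ones, so $\Omega$ is defined on it. Since $\cA$ has a graded projective generator, $\Omega$ extends uniquely to a right exact monoidal functor on $\cA$. It commutes with duals, so it is exact.

Finally, $\mathfrak N$ is the end of $\Omega(P)\otimes\Omega(P)^*$, which can be computed on graded objects $P$. So it is graded by the shifts $s$, and its structure maps are homogeneous.
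\end{proof}

\subsection{The Nichols algebra}

By (F3) and (F4) we have $\cD\simeq\YD{\mathfrak N}(\cC)$, and $F$ forgets the coaction. It remains to show that $\mathfrak N\cong\B(X)$.

The algebra $A$ is the image of the unit under the right adjoint of $F$. So it corresponds to the algebra $\mathfrak N$, with the adjoint action and the regular coaction. The multiplication $F(A)\to A$ corresponds to the counit $\varepsilon$.

By adjunction, $\zem_i$ corresponds to a non-zero homogeneous morphism $\xi_i:\mathfrak N\to X_i$, and $(\varepsilon,\xi_i):\mathfrak N\to\one\oplus X_i$ is an algebra map. Hence the dual morphism embeds $X_i^*$ in the primitive part of $\mathfrak N^*$. These subobjects generate a Hopf subalgebra, which is dual to a Hopf quotient $\pi:\mathfrak N\to\bar{\mathfrak N}$.

The right coinvariants $\mathfrak N^{\mathrm{co}\,\pi}$ form a left coideal that is stable under the adjoint action. So they form a subobject of $A$ in $\cD$. Each $\xi_i$ factors through $\pi$, and $\pi=\varepsilon$ on the coinvariants. Thus all $\zem_i$ vanish on this subobject, and it equals $\one$. Since $\mathfrak N\cong\mathfrak N^{\mathrm{co}\,\pi}\otimes\bar{\mathfrak N}$, the map $\pi$ is an isomorphism.

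So $\mathfrak N^*$ is generated by the primitive objects $X_i^*$, whose degrees in $\mathfrak t^*$ are linearly independent. It is therefore a finite-dimensional $\N^I$-graded Hopf algebra, generated in degree one. The pull-back of $\cC$ to the free abelian group $\Lambda_R$ is equivalent to the category with trivial associator and braiding $q^{(\gamma,\gamma')}$. As $q$ is a root of unity, (F5) applies. Hence $\mathfrak N^*\cong\B(X^*)$, and $\mathfrak N\cong\B(X)$.

\subsection{Half-integral weights}\label{sec:half}

Suppose that $\mu\notin2L^*$. The sublattice $L^0=\{\nu\in L:(\nu,\mu)\in2\Z\}$ is admissible of index two. We have $\W=\W^0\oplus\W^1$, where $\W^0$ is the integrally graded algebra attached to $L^0$. Let $\cC^0=\Rep\V_{L^0}$, and let $Z\in\cC^0$ be the simple object of the coset $L\setminus L^0$. It centralizes $X$.

Since $\W$ is simple, the product $\W^1\otimes\W^1\to\W^0$ is surjective. By associativity it is then bijective, so $\W^1$ is invertible. The inclusion $\W^1\subset Z$ gives $F(\W^1)\cong Z$. Thus under $\Rep\W^0\simeq\YD{\B(X)}(\cC^0)$, the algebra $\W$ corresponds to $\one\oplus Z$ with trivial action and coaction.

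Its local modules are the Yetter--Drinfeld modules over $\B(X)$ in $(\cC^0)^{\rm loc}_{\one\oplus Z}\simeq\cC$. By (F2), which allows half-integrally graded extensions, they form $\Rep\W$. This completes the proof of Theorem~\ref{thm:main}. \qed

\section{Application: Lusztig's quantum groups and Drinfeld centers}\label{sec:app}

In this section we call a braided category \emph{realized} if it is equivalent to $\Rep\W$ for a VOA satisfying parts (1) and (2) of Theorem~\ref{thm:main}.

\begin{corollary}
Let $p\ge3$ be odd and prime to $\det\big((\alpha_i,\alpha_{i'})\big)$. Let $rm$ divide $p-1$, and let $\zeta$ be the primitive $p$-th root of unity with $\zeta^2=e^{-2\pi\ii m/p}$. Then the representation category of Lusztig's small quantum group $u_\zeta(\g)$ is realized. In particular, for every such $p$ this holds for some primitive $p$-th root of unity, provided that $p\equiv1\pmod3$ in type $G_2$.
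\end{corollary}

\begin{proof}
The lattice $\Lambda_R$ is even, so $\zeta^{(\gamma,\gamma)}=q^{(\gamma,\gamma)}$. Thus $G=\Lambda_R/p\Lambda_R$ with this form is a Cartan datum. The category $\cU_q(\g,G)$ is $\Rep u_\zeta(\g)$ with its standard braiding. For the last statement take $m=1$.
\end{proof}

Now let $\g$ be simply-laced and $p\ge2$. Let $\cU$ be the category attached to $G=\Lambda_W/p\Lambda_R$, $Q(\lambda)=e^{\pi\ii(\lambda,\lambda)/p}$ and $\phi(\alpha)=-\alpha$. It is the quantum group side of the conjecture in \cite[Sec.~7]{GLO}.

\begin{corollary}
The Feigin--Tipunin algebra $\W(\g,p)$ is simple and $C_2$-cofinite, and $\Rep\W(\g,p)\simeq\cU$. The reverse category $\cU^{\rm rev}$ and the Drinfeld center $\mathcal Z(\cU)$ are realized as well.
\end{corollary}

\begin{proof}
The first statement is the case $(k,m)=(1,p-1)$, by Example~\ref{ex:FT}. Reversing the braiding replaces $Q$ by $Q^{-1}$. So $\cU^{\rm rev}$ is the case $(k,m)=(p-1,1)$, with Cartan datum $(G,Q^{-1},\phi)$.

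Since $\cU$ is non-degenerate, $\mathcal Z(\cU)\simeq\cU\boxtimes\cU^{\rm rev}$ \cite{Sh}. This is the category of the tensor product of the two VOAs by \cite{Mc23}. For half-integral weights, apply that result to the integrally graded parts and pass to local modules.
\end{proof}

\begin{remark}\label{rem:open}
The condition $rm\mid p-1$ enters in Proposition~\ref{prop:trace}. There the $p-1$ screenings in a simple root direction are distributed evenly over the exponentials in $S_i$. We do not know whether all other roots of unity can be realized in all types. The non-simply-laced Feigin--Tipunin algebras, where $r\mid p$, are also not treated here.
\end{remark}

\appendix

\section{Admissible lattices}\label{app:lattice}

\begin{lemma}
Every Cartan datum $(G,Q,\phi)$ comes from an admissible lattice.
\end{lemma}

\begin{proof}
For $x\in M$ we have $e^{\pi\ii(x,x)}=Q(\phi\bar x)$. So $L_0=\{x\in M:\phi\bar x=0\}$ is an admissible lattice. The group $H=M/L_0$ embeds both in $G_0=L_0^*/L_0$ and in $G$, compatibly with the forms.

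Let $G_0^-$ be $G_0$ with the inverse form, and let $\Delta\subset G_0^-\oplus G$ be the diagonal copy of $H$. It is isotropic. Choose a positive definite even lattice $L_1$ with discriminant form $G_1=\Delta^\perp/\Delta$ \cite{Ni}. The map
\[
\iota:\Delta^\perp\to G_0\oplus G_1,\qquad(x,g)\mapsto\big(x,(x,g)+\Delta\big),
\]
is injective, and it pulls the quadratic form back to $Q(g)$. So $E=\iota(H^\perp\oplus0)$ is isotropic and orthogonal to the image of $\iota$. This image and $E^\perp$ both have order $|G_0||G|/|H|$, so they coincide. Hence $(x,g)\mapsto g$ induces an isometry $E^\perp/E\cong G$.

Let $L\supset L_0\oplus L_1$ be the even lattice defined by $E$. For $x\in H$ we have $(x,0)=\iota(x,x)$. So $M\subset L^*$, and the resulting map $M\to L^*/L\cong G$ is $x\mapsto\phi\bar x$.
\end{proof}

\section{Convergence of the screening integrals}\label{app:estimate}

\begin{lemma}\label{lem:small}
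If $x$ is a sum of $n\ge2$ of the vectors $a_j$, with repetitions allowed, then $h(x)>1$.
\end{lemma}

\begin{proof}
Put $\gamma=\bar x$ and $H=\frac12\tilde C(x,x)\in\Z_{\ge1}$. By \eqref{eq:form} and \eqref{eq:hat},
\[
h(x)=H-\tfrac mp\big(\tfrac12(\gamma,\gamma)-(\rho,\gamma)\big).
\]
If $H=1$, then $x$ is a non-simple positive root of $\tilde\g^{\oplus k}$. So $\gamma$ is a non-simple positive root of $\g$, and the bracket is negative.

Let $H\ge2$. Write $x=\sum_cx_c$ according to the $k$ copies of $\tilde\g$, and put $r_c=\min\{r,(\rho,\bar x_c)\}$. We claim that $(\bar x_c,\bar x_c)\le r_c\,\tilde C(x_c,x_c)$. This is known if $r_c=r$. Otherwise $\bar x_c$ is zero, a short simple root, or twice the short simple root of $G_2$. In these cases the claim reads $0\le0$, $2\le2$, and $8\le2\,\tilde C(x_c,x_c)$ with $\tilde C(x_c,x_c)\ge4$.

Put $R=\sum_cr_c\le\min\{rk,(\rho,\gamma)\}$. The Cauchy--Schwarz inequality gives $(\gamma,\gamma)\le2HR$. So the bracket is at most $R(H-1)\le rk(H-1)$. Therefore $h(x)\ge1+(H-1)/p$.
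\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dom}]
For a subset $U\subset\{1,\dots,n\}$ we have
\[
h\Big(\sum_{u\in U}a_{j_u}\Big)=|U|+\sum_{u<v\text{ in }U}\kappa_{uv}.
\]
By Lemma~\ref{lem:small} there is $0<\delta<1$ such that the last sum is at least $-\delta(|U|-1)$ for all non-empty $U$.

Given distinct points $z_u$ in a bounded set, take a minimal spanning tree on them, with edge lengths $l_1\le\dots\le l_{n-1}$. Add the edges in this order. If the $e$-th edge is the one that first connects $z_u$ to $z_v$, then $l_e\le|z_u-z_v|\le nl_e$. Hence
\[
\prod_{u<v}|z_u-z_v|^{\kappa_{uv}}\le C\prod_el_e^{\,s_e},
\]
where $s_e$ is the sum of the $\kappa_{uv}$ over the pairs first connected at step $e$. The bound on subsets, applied to the components after step $e$, gives $\sigma_e:=s_1+\dots+s_e+\delta e\ge0$. With $l_n:=1$, the product
\[
\prod_el_e^{\,s_e+\delta}=\prod_e(l_e/l_{e+1})^{\sigma_e}
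\]
is therefore bounded.

So our function is at most a constant times $\sum_T\prod_{\{u,v\}\in T}|z_u-z_v|^{-\delta}$, where $T$ runs over all trees on $\{1,\dots,n\}$. Finally $|z_u-z_v|\ge c\,|e^{\ii\theta_u}-e^{\ii\theta_v}|$ with $c>0$ independent of the $R_u$. Each resulting product is integrable, as one sees by integrating over one leaf at a time.
\end{proof}

\end{document}
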